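\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\cube}{\{0,1\}^n}
\newcommand{\nil}{\mathtt{nil}}
\newcommand{\Sample}{\mathtt{Sample}}
\newcommand{\Scan}{\mathtt{Scan}}
\newcommand{\Decode}{\mathtt{Decode}}
\newcommand{\Pick}{\mathtt{PickPoint}}
\newcommand{\Signs}{\mathtt{CheckSigns}}
\newcommand{\TestSet}{\mathtt{TestSet}}
\newcommand{\Dyes}{\mathcal{D}_{\mathrm{yes}}}
\newcommand{\Dno}{\mathcal{D}_{\mathrm{no}}}

\title{Testing Unateness Nearly Optimally in Both Parameters}
\author{Claude}
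\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the query complexity of testing whether $f\colon\cube\to\{0,1\}$ is unate or $\eps$-far from unate is $\tilde\Theta\big((n/\eps)^{2/3}+\sqrt n/\eps\big)$, for every $\eps$ between $2^{-n}$ and a small constant. The best previous upper bounds were $\tilde O(n^{2/3}/\eps^2)$ and $O(n/\eps)$. Our upper and lower bounds differ by a factor of $O(\log n)$ when $\eps\ge 2^{-\sqrt n/20}$, and by $O(\log^{1/3}n)$ when $\eps$ is constant. The tester is built on a new procedure for sampling bichromatic edges, which also gives an adaptive monotonicity tester with $O(\sqrt n\log n/\eps)$ queries.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

Call $f\colon\cube\to\{0,1\}$ \emph{monotone} if switching an input bit from $0$ to $1$ never decreases its value, and \emph{unate} if it becomes monotone after some of its variables are negated. A function is \emph{$\eps$-far} from a property if it disagrees with each function having the property on at least an $\eps$-fraction of the points. An \emph{$\eps$-tester} queries $f$ and, with probability at least $2/3$, accepts if $f$ has the property and rejects if $f$ is $\eps$-far from it. It is \emph{one-sided} if it never rejects a function with the property, and \emph{non-adaptive} if it fixes its queries in advance. Goldreich, Goldwasser, Lehman, Ron and Samorodnitsky \cite{GGLRS00} gave the first testers, with $O(n/\eps)$ queries for monotonicity and $O(n^{3/2}/\eps)$ for unateness.

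For monotonicity, a line of work on directed isoperimetry led to the non-adaptive $\tilde O(\sqrt n/\eps^2)$-query tester of Khot, Minzer and Safra \cite{KMS18}. An adaptive tester whose cost is the total influence of $f$ times $\mathrm{poly}(\log n/\eps)$ appears in \cite{CS19}. For constant $\eps$, the adaptive lower bound rose from $\tilde\Omega(n^{1/4})$ \cite{BB16} to $\tilde\Omega(n^{1/3})$ \cite{CWX17a}, and recently to $\Omega(n^{1/2-c})$ for every $c>0$ \cite{CCCPS25}.

For unateness, the upper bound was lowered to $O(n\log n/\eps)$ in \cite{KS16} and to $O(n/\eps)$ in \cite{BCPRS20}. Testers that are both one-sided and non-adaptive need $\Omega(\sqrt n/\eps)$ queries \cite{BMPR16}, and $\tilde\Omega(n)$ queries for constant $\eps$ \cite{CWX17a}. Using adaptivity, Chen, Waingarten and Xie \cite{CWX17b} reached $\tilde O(n^{3/4}/\eps^2)$, and Chen and Waingarten \cite{CW19} reached $\tilde O(n^{2/3}/\eps^2)$. The latter nearly matches the $\Omega(n^{2/3}/\log^3n)$ lower bound of \cite{CWX17a} for constant $\eps$, but leaves a polynomial gap once $\eps$ is polynomially small.

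We close this gap. Let
\[
Q(n,\eps)=\left(\frac n\eps\right)^{2/3}+\frac{\sqrt n}{\eps}.
\]
The first term dominates when $\eps\ge 1/\sqrt n$.

\begin{theorem}[Main]\label{thm:main}
For all $n\ge2$ and $\eps\in(0,1)$, unateness has an adaptive, one-sided $\eps$-tester that makes $O(Q(n,\eps)\log n)$ queries. When $\eps\ge\log^8n/\sqrt n$, it makes $O\big((n/\eps)^{2/3}\log^{1/3}n\big)$ queries.
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
There is a constant $\eps_0>0$ such that, whenever $2^{-\sqrt n/20}\le\eps\le\eps_0$, every $\eps$-tester for unateness makes $\Omega(Q(n,\eps))$ queries, even if it is adaptive and two-sided.
\end{theorem}

For example, at $\eps=n^{-1/3}$ both earlier upper bounds are about $n^{4/3}$, while the true complexity is $\tilde\Theta(n^{8/9})$. For constant $\eps$ both theorems improve the known logarithmic factors, placing the complexity between $\Omega(n^{2/3})$ and $O(n^{2/3}\log^{1/3}n)$. Below $2^{-\sqrt n/20}$, an elementary argument gives the lower bound $\Omega(Q(n,\eps)/\log(1/\eps))$ (Remark~\ref{rem:tiny}). So the complexity is $\tilde\Theta(Q(n,\eps))$ for all $2^{-n}\le\eps\le\eps_0$, where, as in \cite{CW19}, a tilde hides factors polylogarithmic in $n/\eps$. We do not know whether the remaining logarithmic factors are necessary.

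The same tools improve the dependence on $\eps$ in the bound of \cite{KMS18}, at the price of adaptivity.

\begin{theorem}\label{thm:mono}
Monotonicity has an adaptive, one-sided $\eps$-tester that makes $O(\sqrt n\log n/\eps)$ queries.
\end{theorem}

\subsection{Technical overview}

An edge of the hypercube is \emph{bichromatic} if $f$ differs on its endpoints. Its \emph{sign} records whether $f$ increases or decreases along it. Our tester looks for an \emph{edge violation}: two bichromatic edges of opposite signs along the same variable. We follow the plan of \cite{CWX17b,CW19}, which is to draw a random set of variables, remove the influential ones, and find a birthday collision among the rest. The improvement comes from how these steps are carried out.

\paragraph{Sampling edges.}
Let $\I(S)$ be the total influence of the variables in $S$. We give a procedure that makes $O(1+\I(S)\log n)$ queries in expectation and reports \emph{each} bichromatic edge along $S$ with probability $\Omega(2^{-n})$. Up to a constant, this is the probability achieved by querying all $|S|$ neighbors of a random point.

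An edge can be found by group testing at any noise rate under which both of its endpoints usually keep their values. This is the notion of persistence from \cite{KMS18,CWX17b}. Earlier analyses choose one rate for a whole family of edges and discard the edges that are not persistent. We instead match each edge with the largest dyadic rate at which it is persistent. At twice that rate one of its endpoints is unstable, and a single query detects this with constant probability. Expensive searches at small rates are therefore run only from points that are unstable at small rates, and such points are rare.

Since the guarantee holds for every set and every edge, it does not matter how $S$ was obtained. This avoids the main difficulty in \cite{CW19}, which is to show that preprocessing does not destroy the persistence of the useful edges.

\paragraph{From edges to a violation.}
The edges reported in one call share a vertex, so they may be strongly correlated. To control this, we dualize the inequality of \cite{KMS18,PRW20}. The result is a weighting of the bichromatic edges that has $\ell_2$-norm at most $1$ at every vertex and gives both signs of variable $i$ the same mass $\mu_i$, with $\sum_i\mu_i=\Omega(\eps)$.

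Suppose $S$ has $m$ variables and mass $\eta$. We sample repeatedly, removing each variable once we see an edge along it. The removed variables have known signs, so on them we face a monotonicity problem. The remaining variables have small total influence, so sampling from them is cheap. One of the two parts has mass at least $\eta/2$, and in either case $O(\sqrt m/\eta)$ further samples find a violation. A random set typically has $\eta\approx\eps m/n$. Ignoring logarithms, the cost is $m+n/(\eps\sqrt m)$, whose minimum over $m\le n$ has order $Q(n,\eps)$.

\paragraph{The lower bound.}
We adapt the construction of \cite{CWX17a}, which builds on \cite{Tal96,BB16}. A random DNF on hidden literals splits a constant fraction of the cube into cells. We put a literal of a random data variable on a $\Theta(\eps)$-fraction of the cells, and a random constant on the others. A union bound over the decision tree shows that a $q$-query algorithm can flip only $\ell=O(\min\{q,n\})$ new variables at a time while staying in a cell. It therefore learns about $\eps q\ell/n$ of the literals, and sees the same variable twice with probability about $\eps^2q^2\ell/n^2$. This is small unless $q=\Omega(Q(n,\eps))$.

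\subsection{Organization}

Section~\ref{sec:pre} fixes notation. Section~\ref{sec:sample} constructs the edge sampler and Section~\ref{sec:weights} the weighting. Section~\ref{sec:set} combines them to test a given set of variables. Theorems~\ref{thm:main} and~\ref{thm:mono} are proved in Section~\ref{sec:main}. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}, which does not depend on Sections~\ref{sec:sample}--\ref{sec:main}.

\section{Preliminaries}\label{sec:pre}

Logarithms are in base $2$. For $T\subseteq[n]$, the point $x^{(T)}$ is $x$ with the bits in $T$ flipped, and $x^{(i)}=x^{(\{i\})}$. A \emph{$p$-random} subset of a set contains each element independently with probability $p$. A \emph{uniform} subset is a $(1/2)$-random subset.

A bichromatic edge $\{x,x^{(i)}\}$ has sign $+$ if $f(x)=x_i$, and sign $-$ otherwise. Let $\Inf_i^+$ and $\Inf_i^-$ be the probabilities, over a uniform $x$, that $\{x,x^{(i)}\}$ is bichromatic with the indicated sign. Put $\Inf_i=\Inf_i^++\Inf_i^-$ and $\I(S)=\sum_{i\in S}\Inf_i$. Flipping the variables of a fixed set $T$ one at a time shows that
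\begin{equation}\label{eq:union}
\Pr_x\big[f(x)\ne f(x^{(T)})\big]\le\I(T).
\end{equation}
Since $\Inf_i^+-\Inf_i^-=\E_x[(2f(x)-1)(2x_i-1)]$, Bessel's inequality and Cauchy--Schwarz give $\sum_i|\Inf_i^+-\Inf_i^-|\le\sqrt n$. Hence
\begin{equation}\label{eq:highinf}
\sum_{i\in[n]}\min\{\Inf_i^+,\Inf_i^-\}\ge\frac{\I([n])-\sqrt n}{2}.
\end{equation}

We rely on the robust directed Talagrand inequality. It was proved in \cite{KMS18} with a logarithmic loss, which was removed in \cite[Theorem 2.7]{PRW20}; see also \cite{BKR20}.

\begin{lemma}[\cite{KMS18,PRW20}]\label{lem:KMS}
There is a constant $c_0\in(0,1]$ with the following property. Let $f$ be $\eps$-far from monotone. Assign each bichromatic edge of sign $-$ to one of its endpoints arbitrarily, and let $\deg(x)$ be the number of edges assigned to $x$. Then $\E_x\big[\sqrt{\deg(x)}\big]\ge c_0\eps$.
\end{lemma}

For a random variable $Z\ge0$ with positive mean, we use the Paley--Zygmund bounds $\Pr[Z>0]\ge\E[Z]^2/\E[Z^2]$ and $\Pr[Z\ge\E[Z]/2]\ge\E[Z]^2/(4\E[Z^2])$.

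Our testers reject only after finding a witness, so they are one-sided. It suffices to find a witness with probability $\Omega(1)$ using $O(q)$ queries \emph{in expectation}. By Markov's inequality, aborting after $Cq$ queries for a large constant $C$ keeps the success probability $\Omega(1)$, and $O(1)$ repetitions raise it to $2/3$.

\section{Sampling Bichromatic Edges}\label{sec:sample}

This section proves the following lemma, which makes no assumption on $f$.

\begin{lemma}[The Sampling Lemma]\label{lem:sample}
There are a constant $\beta\in(0,1)$ and a procedure $\Sample(S)$ that, given $S\subseteq[n]$ and query access to $f$, reports a set of bichromatic edges along variables in $S$ such that:
\begin{enumerate}
\item[(i)] the expected number of queries is $O(1+\I(S)\log n)$;
\item[(ii)] each bichromatic edge along a variable in $S$ is reported with probability at least $2\beta/2^n$;
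\item[(iii)] the execution can be coupled with a uniformly distributed point $x$, called its \emph{center}, so that every reported edge contains $x$.
\end{enumerate}
\end{lemma}

\subsection{Persistence at different scales}

Fix $f$ and $S$. Let $\delta=1/40$ and $L=\lceil\log(n/\delta)\rceil$. For $0\le k\le L$, a \emph{$k$-block} is a $2^{-k}$-random subset of $S$. Define
\[
d(x,B)=\Pr_{T\subseteq B}\big[f(x^{(T)})\ne f(x)\big]\qquad\text{and}\qquad d_k(x)=\E_B\big[d(x,B)\big],
\]
where $T$ is a uniform subset of $B$, and the expectation is over a $k$-block $B$. Call $x$ \emph{unstable} if $d_k(x)\ge\delta/2$ for some $k$.

The second bound below is a standard square-function estimate.

\begin{claim}\label{clm:scales}
We have $\E_x[d_k(x)]\le2^{-k-1}\I(S)$ for every $k$, and $\sum_{k=0}^L2^k\,\E_x[d_k(x)^2]\le\I(S)$.
\end{claim}

\begin{proof}
A uniform subset $T$ of a $k$-block is a $2^{-k-1}$-random subset of $S$, so the first bound follows from (\ref{eq:union}). For the second, let $F=(-1)^f$. Then $2d_k(x)=|F(x)-\E_T[F(x^{(T)})]|$, and Parseval's identity gives
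\[
4\,\E_x[d_k(x)^2]=\sum_{A\subseteq[n]}\hat F(A)^2\Big(1-(1-2^{-k})^{|A\cap S|}\Big)^2\le\sum_{A\subseteq[n]}\hat F(A)^2\min\big\{1,2^{-k}|A\cap S|\big\}^2 .
\]
Now use $\sum_{k\ge0}2^k\min\{1,2^{-k}a\}^2\le4a$ and $\sum_A\hat F(A)^2|A\cap S|=\I(S)$.
\end{proof}

\subsection{Searching around a point}

The subroutine $\Decode$ below is a variant of \textsc{AE-Search} \cite{CWX17b} that tolerates a constant error rate. The idea of checking a point cheaply before searching around it also appears in the \texttt{Find-Hi-Inf} procedure of \cite{CW19}. Let $t=\lceil25\ln(2n)\rceil$.

\begin{framed}
\noindent Subroutine $\Decode(x,B)$
\begin{enumerate}
\item Draw uniform subsets $T_1,\dots,T_t$ of $B$ and query each $f(x^{(T_r)})$.
\item The \emph{score} of $j\in B$ is the number of $r$ for which the statements ``$j\in T_r$'' and ``$f(x^{(T_r)})\ne f(x)$'' are both true or both false.
\item For a variable $j$ of highest score, query $f(x^{(j)})$. Report $\{x,x^{(j)}\}$ if it is bichromatic.
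\end{enumerate}
\noindent Subroutine $\Scan(x,S)$

\smallskip\noindent Query $f(x)$. Then do the following for each $k=1,\dots,L$.
\begin{enumerate}
\item Draw a uniform subset $T$ of a $(k-1)$-block. If $f(x^{(T)})=f(x)$, skip step 2.
\item Repeat $2^k$ times: draw a $k$-block $B$ and a uniform subset $T$ of $B$, and run $\Decode(x,B)$ if $f(x^{(T)})\ne f(x)$.
\end{enumerate}
\end{framed}

\begin{lemma}\label{lem:scan}
The expected number of queries of $\Scan(x,S)$ is at most $L+1+c(x)$, where $c(x)\ge0$ and $\E_x[c(x)]=O(\I(S)\log n)$. Every bichromatic edge along a variable in $S$ has an unstable endpoint $x$ such that $\Scan(x,S)$ reports the edge with probability $\Omega(1)$.
\end{lemma}

\begin{proof}
We may take
\[
c(x)=\sum_{k=1}^L2^kd_{k-1}(x)\big(1+(t+1)d_k(x)\big).
\]
Claim~\ref{clm:scales} and the inequality $2d_{k-1}d_k\le d_{k-1}^2+d_k^2$ give $\E_x[c(x)]\le\big(L+\tfrac32(t+1)\big)\I(S)$.

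Let $e$ be a bichromatic edge along $i\in S$. For $z\in e$, put $d_k'(z)=\E_B[d(z,B\setminus\{i\})]$, where $B$ is a $k$-block. Then $d_k(z)\ge d_k'(z)/2$, because $i$ is left unflipped with probability at least $1/2$, independently of the other variables. Let $k\ge1$ be smallest such that $d_k'(z)\le\delta$ for both $z\in e$. It exists because $d_L'(z)\le n2^{-L}\le\delta$.

We claim that some endpoint $x$ has $d_{k-1}(x)\ge\delta/2$. For $k\ge2$ this follows from the minimality of $k$. For $k=1$, flipping a uniform subset of $S$ produces the same distribution from both endpoints, so their values of $d_0$ add up to $1$. Thus $x$ is unstable, and $\Scan(x,S)$ executes step 2 for this $k$ with probability at least $\delta/2$.

Consider one repetition of that step. The block $B$ contains $i$ with probability $2^{-k}$. Independently, by Markov's inequality, with probability at least $1/2$ we have $d(z,B\setminus\{i\})\le1/10$ for both $z\in e$. Fix such a $B$. For a uniform $T\subseteq B$, the statement ``$f(x^{(T)})\ne f(x)$'' agrees with ``$i\in T$'' with probability at least $9/10$. In particular, $\Decode$ is called with probability at least $2/5$. For $j\ne i$, the same statement agrees with ``$j\in T$'' with probability at most $6/10$. By Hoeffding's inequality, with probability at least $1-ne^{-2(0.15)^2t}\ge1/2$, the variable $i$ is the only one with score above $3t/4$.

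So each of the $2^k$ repetitions reports $e$ with probability at least $2^{-k}/10$. Overall, $e$ is reported with probability at least $(\delta/2)(1-e^{-1/10})$.
\end{proof}

\subsection{Choosing the point}

Running $\Scan$ from a uniform point would already prove Lemma~\ref{lem:sample} with $O((1+\I(S))\log n)$ queries. To avoid paying $\log n$ when $\I(S)$ is small, we first apply a two-query filter. A point that passes is then resampled inside a subcube, chosen by a randomized version of the Calder\'on--Zygmund stopping rule. Step 3 is a sequential test with a shared query budget; a similar test is used in \cite{BDK26}.

Let $\alpha=\delta/16$, and let $C_1$ be a sufficiently large integer constant.

\begin{framed}
\noindent Subroutine $\Pick(S)$
\begin{enumerate}
\item Draw a uniform point $z$ and a uniform $T\subseteq S$. Let $b=f(z^{(T)})$. If $f(z)=b$, return $\nil$.
\item Let $B_0=S$. For $k=1,\dots,L$, let $B_k$ be a uniform subset of $B_{k-1}$, and let $B_{L+1}=\emptyset$. Define the subcubes $G_k=\{z^{(T')}:T'\subseteq B_k\}$.
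\item Draw $\tau$ uniformly from $[C_1L]$ and start at level $0$. At level $k$, query independent uniform points of $G_k$. Move to level $k+1$ as soon as less than a $2\alpha$-fraction of the queries made at level $k$ have returned $1-b$. Stop at the $\tau$th query of this step, and let $\kappa$ be its level. If level $L+1$ is left before then, return $\nil$.
\item Return a uniform point of $G_\kappa$.
\end{enumerate}
\end{framed}

\begin{lemma}\label{lem:pick}
$\Pick(S)$ makes $O(1+\I(S)\log n)$ queries in expectation and returns a point with probability at most $\I(S)/2$. Each point is returned with probability at most $2^{-n}$, and each unstable point with probability $\Omega(2^{-n})$.
\end{lemma}

\begin{proof}
Step 1 is passed with probability $\E_z[d_0(z)]\le\I(S)/2$. This gives the first sentence.

For the analysis, imagine that steps 2--4 are executed even when $f(z)=b$. Let $g_k$ be the fraction of points in $G_k$ with value $1-b$, and set $g_\kappa=0$ if $\kappa$ is undefined. Fix $k$ and condition on $b$, on all the sets $B_j$, and on $G_k$. This determines $G_0,\dots,G_k$. Given $G_0$, the bit $b$ is independent of $z$, so $z$ is still uniform in $G_k$. It is also independent of the event $\kappa=k$, which depends only on $\tau$ and the samples from $G_0,\dots,G_k$. Hence, given $\kappa=k$, step 1 is passed with probability $g_k$, and the point drawn in step 4 is an independent copy of $z$. Averaging over the conditioning and summing over $k$ gives
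\begin{equation}\label{eq:density}
\Pr[\Pick(S)=x]=2^{-n}\,\E[g_\kappa\mid z=x].
\end{equation}
This is at most $2^{-n}$.

Now let $x$ be unstable, and condition on $z=x$ and on $b$. If $b\ne f(x)$, then $g_{L+1}=1$. If $b=f(x)$, then $g_k=d(x,B_k)$ has mean at least $8\alpha$ for some $k$, since $B_k$ is a $k$-block. In both cases, with probability at least $4\alpha$ some level has $g_k\ge4\alpha$. Fix sets $B_j$ for which this happens, and let step 3 run without a time limit.

The process stays at level $k$ as long as a random walk with drift $g_k-2\alpha$ remains nonnegative. If $g_k\ge4\alpha$, it stays forever with probability at least some $c>0$ depending only on $\alpha$. So $\kappa$ is defined with probability at least $c$. If $g_k<\alpha$, Hoeffding's inequality shows that it stays for more than $r$ queries with probability at most $e^{-2\alpha^2r}$. The expected number of queries made at all such levels is therefore $O(L)$. The $\tau$th query is among them with probability $O(1/C_1)$, which is at most $c/2$ for large $C_1$.

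Thus $g_\kappa\ge\alpha$ with probability at least $c/2$, and the expectation in (\ref{eq:density}) is at least $2c\alpha^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
$\Sample(S)$ runs $\Pick(S)$ and, if it gets a point $x$, runs $\Scan(x,S)$. By Lemmas~\ref{lem:scan} and~\ref{lem:pick}, the expected cost of the second step is at most $(L+1)\I(S)/2+\E_x[c(x)]$. This proves (i). The same two lemmas give (ii).

For (iii), take the returned point as the center. If $\Pick$ returns $\nil$, choose the center $x$ with probability proportional to $2^{-n}-\Pr[\Pick(S)=x]$. This choice is made only in the analysis.
\end{proof}

\section{The Weights Lemma}\label{sec:weights}

The lemma in this section takes the place of the Scores Lemma of \cite{CWX17b,CW19}. It does not involve persistence and loses only a constant factor.

\begin{definition}
A \emph{weighting} gives each bichromatic edge $e$ a number $w(e)\ge0$ so that $\sum_{e\ni x}w(e)^2\le1$ for every point $x$. For $a\in\{+,-\}$, let $w_i^a(x)$ be the weight of $\{x,x^{(i)}\}$ if this edge is bichromatic with sign $a$, and $0$ otherwise. Put $\mu_i^a=\E_x[w_i^a(x)]$.
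\end{definition}

From now on, let $\gamma=c_0\eps/2$.

\begin{lemma}[The Weights Lemma]\label{lem:weights}
If $f$ is $\eps$-far from unate, there is a weighting with $\mu_i^+=\mu_i^-=:\mu_i$ for every $i$ and $\sum_i\mu_i=\gamma$. If $f$ is $\eps$-far from monotone, there is a weighting with $\sum_i\mu_i^-\ge\gamma$.
\end{lemma}

\begin{proof}
Let $\mathcal A=\{+,-\}^n$ in the first case and $\mathcal A=\{(-,\dots,-)\}$ in the second. For $a\in\mathcal A$, let $E_a$ consist of the bichromatic edges along $i$ with sign $a_i$, over all $i$. Negating the variables with $a_i=+$ turns $E_a$ into the set of edges of sign $-$ of a function that is $\eps$-far from monotone. So Lemma~\ref{lem:KMS} applies to each $E_a$.

Consider the following zero-sum game. The maximizer chooses $v(x,e)\ge0$ for each bichromatic edge $e$ and each $x\in e$, subject to $\sum_{e\ni x}v(x,e)^2\le1$ for all $x$. The minimizer chooses $a\in\mathcal A$ and an endpoint $o(e)$ of every bichromatic edge. The payoff is $2^{-n}\sum_{e\in E_a}v(o(e),e)$.

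Fix a distribution over pairs $(a,o)$. Let $a_i^*$ be the more likely value of $a_i$, so that $a^*\in\mathcal A$. Each $e\in E_{a^*}$ has an endpoint $x$ with $\Pr[e\in E_a\text{ and }o(e)=x]\ge1/4$. Assign $e$ to that endpoint. Set $v(x,e)=1/\sqrt{\deg(x)}$ if $e$ is assigned to $x$, and $v(x,e)=0$ otherwise. This $v$ is feasible, and its expected payoff is at least $\E_x[\sqrt{\deg(x)}]/4\ge\gamma/2$.

The payoff is linear in $v$, and $v$ ranges over a compact convex set. By the minimax theorem, a single $v$ has payoff at least $\gamma/2$ against every $(a,o)$. Let $w(e)=\min_{x\in e}v(x,e)$, which is a weighting. Taking $o(e)$ to be the minimizing endpoint, we get
\[
\sum_{i\in[n]}\mu_i^{a_i}=\frac2{2^n}\sum_{e\in E_a}w(e)\ge\gamma\qquad\text{for all }a\in\mathcal A.
\]
This proves the second statement. In the first case it says that $\sum_i\min\{\mu_i^+,\mu_i^-\}\ge\gamma$. Scale down the heavier sign of each variable, and then scale down all weights, to obtain the required equalities.
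\end{proof}

We connect weightings to the sampler as follows. For a call to $\Sample(S)$ with center $x$, and for $i\in S$, let $Y_i^a=w_i^a(x)$ if $\{x,x^{(i)}\}$ is reported, and $Y_i^a=0$ otherwise. Lemma~\ref{lem:sample} gives
\begin{equation}\label{eq:Y}
0\le Y_i^a\le w_i^a(x)\qquad\text{and}\qquad\E[Y_i^a]\ge\beta\mu_i^a.
\end{equation}
When $f$ is $\eps$-far from unate, we fix a weighting from the first part of Lemma~\ref{lem:weights} and write $\mu(S)=\sum_{i\in S}\mu_i$. The algorithms do not know this weighting.

\section{Testing a Set of Variables}\label{sec:set}

We show how to find a violation within any set $S$ for which $\mu(S)$ is large.

\subsection{Variables with known signs}

Suppose we are given a set $K$ with $|K|\le m$, signs $(s_i)_{i\in K}$, and $\eta\in(0,1]$. The procedure $\Signs(K,s,m,\eta)$ performs $\lceil\sqrt m/\eta\rceil$ independent trials. Each trial draws a $(1/\sqrt m)$-random subset $T$ of $K$ and runs $\Sample(T)$.

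\begin{lemma}\label{lem:signs}
$\Signs$ makes $O\big((\sqrt m+\I(K)\log n)/\eta\big)$ queries in expectation. If some weighting satisfies $\sum_{i\in K}\mu_i^{-s_i}\ge\eta$, then with probability $\Omega(1)$ it reports an edge of sign $-s_i$ along some $i\in K$.
\end{lemma}

\begin{proof}
Let $r=1/\sqrt m$. The cost follows from Lemma~\ref{lem:sample} and $\E[\I(T)]=r\I(K)$.

Let $\eta'=\sum_{i\in K}\mu_i^{-s_i}$. For one trial put $Z=\sum_{i\in T}Y_i^{-s_i}$, so that $\E[Z]\ge\beta r\eta'$ by (\ref{eq:Y}). The center $x$ is uniform for every value of $T$, so it is independent of $T$. Fix $x$ and write $v_i=w_i^{-s_i}(x)$. Then $v_i\le1$, and $\sum_{i\in K}v_i\le\sqrt m=1/r$ by Cauchy--Schwarz. Therefore
\[
\E_T\Big[\Big(\sum_{i\in T}v_i\Big)^2\Big]\le r\sum_{i\in K}v_i^2+r^2\Big(\sum_{i\in K}v_i\Big)^2\le2r\sum_{i\in K}v_i.
\]
Averaging over $x$ gives $\E[Z^2]\le2r\eta'$. So each trial succeeds with probability at least $\Pr[Z>0]\ge\beta^2r\eta/2$, and there are at least $1/(r\eta)$ trials.
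\end{proof}

\subsection{Variables with unknown signs}

\begin{lemma}\label{lem:collision}
Let $f$ be $\eps$-far from unate, let $U\subseteq[n]$, and let $\sigma=(\sum_{i\in U}\mu_i^2)^{1/2}$. If $N\sigma\ge1$, then $2N$ independent calls to $\Sample(U)$ report an edge violation with probability at least $\beta^4/4$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_N$ and $y_1,\dots,y_N$ be the centers of the calls. Let $A_i$ be the sum of $Y_i^+$ over the first $N$ calls, and $A_i'$ the sum of $Y_i^-$ over the last $N$. A violation is reported whenever $Z=\sum_{i\in U}A_iA_i'$ is positive. By (\ref{eq:Y}), we have $\E[Z]\ge\beta^2N^2\sigma^2$ and
\[
Z\le\sum_{j,k\in[N]}h(x_j,y_k),\qquad\text{where}\quad h(x,y)=\sum_{i\in U}w_i^+(x)\,w_i^-(y).
\]
Note that $\E[h]=\sigma^2$. By Cauchy--Schwarz, $h\le1$ everywhere, $\E_y[h(x,y)]\le\sigma$ for every $x$, and $\E_x[h(x,y)]\le\sigma$ for every $y$. So $\E[h(x_j,y_k)h(x_{j'},y_{k'})]$ is at most $\sigma^4$, $\sigma^3$ or $\sigma^2$, according as none, one or both of the equalities $j=j'$ and $k=k'$ hold. Thus
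\[
\E[Z^2]\le N^4\sigma^4+2N^3\sigma^3+N^2\sigma^2\le4N^4\sigma^4,
\]
and $\Pr[Z>0]\ge\beta^4/4$.
\end{proof}

\subsection{The $\TestSet$ procedure}

The first step of the following procedure is our version of the preprocessing in \cite{CW19}. We write $m=|S|$. If $m=0$ the procedure does nothing.

\begin{framed}
\noindent Procedure $\TestSet(S,\eta)$
\begin{enumerate}
\item Set $U=S$. Repeat $\lceil m\log n\rceil$ times: run $\Sample(U)$ and, for each reported edge, remove its variable $i$ from $U$ and record its sign $s_i$.
\item Run $\Signs(S\setminus U,s,m,\eta/2)$.
\item Run $\Sample(U)$ another $2\lceil2\sqrt m/\eta\rceil$ times, keeping $U$ fixed.
\item Output an edge violation if the reported edges contain one.
\end{enumerate}
\end{framed}

\begin{lemma}\label{lem:testset}
For $\eta\in(0,1]$, the expected number of queries of $\TestSet(S,\eta)$ is
\[
O\left(m\log n+\frac{\sqrt m+\I(S)\log n}{\eta}\right).
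\]
If $f$ is $\eps$-far from unate and $\mu(S)\ge\eta$, it finds an edge violation with probability $\Omega(1)$.
\end{lemma}

\begin{proof}
There are $2^{n-1}\Inf_i$ bichromatic edges along $i$, and a call reports at most one of them. So, whatever the current set $U$ is, a call in step 1 removes a given $i\in U$ with probability at least $\beta\,\Inf_i$. If $U_j$ denotes the set after $j$ calls, then
\[
\E[\I(U_j)]\le\sum_{i\in S}\Inf_i\,(1-\beta\,\Inf_i)^j.
\]
The right side sums over $j\ge0$ to at most $m/\beta$, so step 1 costs $O(m\log n)$ in expectation. It is also at most $m/(\beta j)$ for $j\ge1$. Hence the final set has $\E[\I(U)]=O(1/\log n)$, and step 3 costs $O(\sqrt m/\eta)$ in expectation. Lemma~\ref{lem:signs} bounds the cost of step 2.

Now fix any outcome of step 1. If $\mu(S\setminus U)\ge\eta/2$, then by Lemma~\ref{lem:signs}, step 2 contradicts a recorded sign with probability $\Omega(1)$. Otherwise $\mu(U)\ge\eta/2$, so $(\sum_{i\in U}\mu_i^2)^{1/2}\ge\eta/(2\sqrt m)$, and Lemma~\ref{lem:collision} applies to step 3.
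\end{proof}

\section{The Main Algorithm}\label{sec:main}

The algorithm has one parameter $p$, the rate at which variables are sampled.

\begin{lemma}\label{lem:tradeoff}
For every $p\in[1/n,1]$, unateness has a one-sided $\eps$-tester whose number of queries is
\begin{equation}\label{eq:tradeoff}
O\left(pn\log n+\frac{\sqrt n}{\eps\sqrt p}+\frac{\sqrt n}{\eps}\cdot\log n\cdot\log^2\frac2p\right).
\end{equation}
\end{lemma}

Let $f$ be $\eps$-far from unate. Put $\eta=p\gamma/4$ and $H=\{i:\mu_i\ge\eta\}$. One of the following holds.
\begin{itemize}
\item[] \textbf{Case 0:} $\I([n])>5\sqrt n$.
\item[] \textbf{Case 1:} $\I([n])\le5\sqrt n$ and $\mu([n]\setminus H)\ge\gamma/2$.
\item[] \textbf{Case 2:} $\I([n])\le5\sqrt n$ and $\mu(H)\ge\gamma/2$.
\end{itemize}
For each case we give an algorithm that, when the case holds, has expected cost within (\ref{eq:tradeoff}) and finds a violation with probability $\Omega(1)$. Running all three, with the cutoffs and repetitions described in Section~\ref{sec:pre}, proves Lemma~\ref{lem:tradeoff}.

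\subsection{The algorithm for Case 0}

This case is known \cite{BCPRS20,CWX17b}, and we include the short argument. For each power of two $k\in[2,2\sqrt n]$, perform $\lceil\sqrt n/k\rceil$ trials. A trial picks $i\in[n]$ uniformly and queries $k$ random edges along $i$. The total cost is $O(\sqrt n\log n)$.

Let $n_k$ be the number of variables with $\min\{\Inf_i^+,\Inf_i^-\}\in[1/k,2/k)$. By (\ref{eq:highinf}) these minima sum to at least $2\sqrt n$, and those below $1/\sqrt n$ contribute at most $\sqrt n$. So $\sum_k2n_k/k\ge\sqrt n$. A trial with parameter $k$ that picks one of these $n_k$ variables sees both signs with probability at least $1-2/e>1/4$. The success probabilities of all trials therefore add up to at least
\[
\sum_k\frac{\sqrt n}{k}\cdot\frac{n_k}{4n}\ge\frac18.
\]
By independence, some trial succeeds with probability at least $1-e^{-1/8}$.

\subsection{The algorithm for Case 1}

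Draw a $p$-random set $S\subseteq[n]$ and run $\TestSet(S,\eta)$. We have $\E[|S|]=pn$ and $\E[\I(S)]\le5p\sqrt n$. By Lemma~\ref{lem:testset} and Jensen's inequality, the expected cost is
\[
O\left(pn\log n+\frac{\sqrt{pn}+p\sqrt n\log n}{p\eps}\right),
\]
which is within (\ref{eq:tradeoff}).

Let $X=\mu(S\setminus H)$. Then $\E[X]\ge2\eta$ and $\mathrm{Var}[X]\le p\sum_{i\notin H}\mu_i^2\le\eta\,\E[X]\le\E[X]^2/2$. By Paley--Zygmund, $\mu(S)\ge\eta$ with probability at least $1/6$. When this happens, Lemma~\ref{lem:testset} gives a violation with probability $\Omega(1)$.

\subsection{The algorithm for Case 2}

Let $\lambda=\lfloor\log(8/p)\rfloor$. For each $j\in[\lambda]$, draw a $\min\{1,\lambda2^{-j}\}$-random set $S_j\subseteq[n]$ and run $\Sample(S_j)$ a total of $2\lceil2^j/\gamma\rceil$ times. The expected cost is
\[
\sum_{j=1}^\lambda O\left(\frac{2^j}{\eps}\Big(1+\lambda2^{-j}\sqrt n\log n\Big)\right)=O\left(\frac1{p\eps}+\frac{\lambda^2\sqrt n\log n}{\eps}\right).
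\]
This is within (\ref{eq:tradeoff}) because $1/p\le\sqrt{n/p}$.

Since $\gamma2^{-\lambda}<\eta$, the sets $H_j=\{i:\gamma2^{-j}<\mu_i\le\gamma2^{1-j}\}$ with $j\in[\lambda]$ cover $H$. Some $j$ has $\mu(H_j)\ge\gamma/(2\lambda)$, and hence $|H_j|\ge2^j/(4\lambda)$. For this $j$, the set $S_j$ meets $H_j$ with probability at least $1-e^{-1/4}$. Lemma~\ref{lem:collision} then applies to $S_j$ with $\sigma\ge\gamma2^{-j}$. This completes the proof of Lemma~\ref{lem:tradeoff}.

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:mono}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Lemma~\ref{lem:tradeoff}. If $\eps\le1/\sqrt n$, take $p=1$. Since $n\le\sqrt n/\eps$, the cost is $O(\sqrt n\log n/\eps)$.

If $\eps>1/\sqrt n$, take $p=(\eps^2n)^{-1/3}$. Then $pn=\sqrt n/(\eps\sqrt p)=(n/\eps)^{2/3}$. Since $\log^2(2/p)=O(1/\sqrt p)$, the cost is $O((n/\eps)^{2/3}\log n)$.

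If $\eps\ge\log^8n/\sqrt n$, take $p=(\eps^2n\log^2n)^{-1/3}$ instead. The first two terms of (\ref{eq:tradeoff}) both equal $(n/\eps)^{2/3}\log^{1/3}n$. The third is at most a constant times
\[
\frac{\sqrt n}{\eps}\log^3n=\Big(\frac n\eps\Big)^{2/3}\frac{\log^3n}{(\eps\sqrt n)^{1/3}}\le\Big(\frac n\eps\Big)^{2/3}\log^{1/3}n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
Let $f$ be $\eps$-far from monotone. A witness is any bichromatic edge of sign $-$. If $\I([n])>5\sqrt n$, then by (\ref{eq:highinf}) a uniform edge is a witness with probability at least $2/\sqrt n$, so $O(\sqrt n)$ random edges suffice. Otherwise, run $\Signs([n],(+,\dots,+),n,\gamma)$. By Lemmas~\ref{lem:weights} and~\ref{lem:signs}, it finds a witness with probability $\Omega(1)$ at expected cost $O(\sqrt n\log n/\eps)$. The tester runs both algorithms, with cutoffs and repetitions as before.
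\end{proof}

\section{The Lower Bound}\label{sec:lower}

In this section $n$ is sufficiently large, which the hypothesis of Theorem~\ref{thm:lower} guarantees when $\eps_0$ is small. Fix $\rho\in[2^{-\sqrt n/20},1/3]$. All $o(1)$ terms tend to $0$ with $n$, uniformly in the other parameters.

\subsection{The distributions $\Dyes$ and $\Dno$}

Let $\theta=1/\sqrt n$. A function is drawn as follows.
\begin{enumerate}
\item Draw a labeling $\phi\in\{0,1,*\}^n$ uniformly. Let $D=\{i:\phi_i=*\}$ and $M=[n]\setminus D$.
\item Let $N=\lceil(1-\theta)^{-|M|/2}\rceil$. Draw independent $\theta$-random subsets $T_1,\dots,T_N$ of $M$, called \emph{terms}. A point $x$ \emph{satisfies} $T_j$ if $x_i=\phi_i$ for all $i\in T_j$.
\item For each $j\in[N]$ independently, with probability $1-\rho$ let $h_j$ be a uniformly random constant function. Otherwise draw $k_j\in D$ uniformly and let $h_j(x)=x_{k_j}\oplus b_j$. In $\Dno$, the bits $b_j$ are uniform and independent. In $\Dyes$, we draw one uniform $s\in\{0,1\}^D$ and set $b_j=s_{k_j}$. (If $D=\emptyset$, every $h_j$ is constant.)
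\item Set $f(x)=0$ if $x$ satisfies no term, $f(x)=h_j(x)$ if it satisfies only $T_j$, and $f(x)=1$ if it satisfies at least two terms.
\end{enumerate}
Call $\phi$ \emph{typical} if $|D|\ge n/4$ and $|M|\ge n/2$. This holds with probability $1-o(1)$.

\begin{lemma}\label{lem:far}
Every function in the support of $\Dyes$ is unate. There is a constant $c_1\in(0,1/2)$ such that $f\sim\Dno$ is $c_1\rho$-far from unate with probability at least $c_1$.
\end{lemma}

\begin{proof}
For $i\in M$, changing $x_i$ to $\phi_i$ can only enlarge the set of satisfied terms and changes no $h_j(x)$. So it cannot decrease $f$. Flipping $i\in D$ leaves the satisfied terms unchanged, so in $\Dyes$ the sign of every bichromatic edge along $i$ is determined by $s_i$. This proves the first statement.

Fix a typical $\phi$. The \emph{cell} of $j$ is the set of points satisfying $T_j$ and no other term. Let $a_j$ be its measure and $a=\sum_ja_j$. A point $x$ satisfies a random term with probability $P=(1-\theta)^{z(x)}$, where $z(x)=|\{i\in M:x_i\ne\phi_i\}|$. By Chebyshev's inequality, at least $3/4$ of the points have $|z(x)-|M|/2|\le\sqrt n$. For these points $NP\in[1/4,8]$, so they lie in a cell with probability $NP(1-P)^{N-1}=\Omega(1)$. Hence $\E[a]\ge2c$ for a constant $c>0$, and $a\ge c$ with probability at least $c$. Also, since $a_j\le2^{-|T_j|}$ and $N\le4e^{\theta|M|/2}$,
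\[
\E\Big[\sum_ja_j^2\Big]\le N(1-3\theta/4)^{|M|}\le4e^{-\theta|M|/4}\le4e^{-\sqrt n/8}.
\]

For $k\in D$ and $b\in\{0,1\}$, let $W_{k,b}$ be the total measure of the cells with $h_j=x_k\oplus b$. Given the terms, each $W_{k,b}$ has mean $\bar W=\rho a/(2|D|)$, and their variances add up to at most $\sum_ja_j^2$. Let $R=\sum_{k,b}|W_{k,b}-\bar W|$. Cauchy--Schwarz gives $\E[R]\le\sqrt{8n}\,e^{-\sqrt n/16}=o(\rho)$.

Cells are disjoint and closed under flipping variables in $D$. For each $k\in D$, a unate function forbids one of the two signs along $k$. It must then differ from $f$ on at least half of every cell whose function is the literal of $x_k$ with that sign. So the distance from $f$ to unateness is at least
\[
\frac12\sum_{k\in D}\min\{W_{k,0},W_{k,1}\}\ge\frac12\Big(\frac{\rho a}{2}-R\Big).
\]
With probability at least $c-o(1)$ this is at least $c\rho/8$. Take $c_1=c/8$.
\end{proof}

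The main step is the following lemma.

\begin{lemma}\label{lem:indist}
Let $q\ge n^{3/5}$, $\ell=\min\{48q,n\}$ and $\xi=16\rho q\sqrt\ell/n$. For every deterministic decision tree of depth at most $q$, the acceptance probabilities under $\Dyes$ and $\Dno$ differ by at most $4\xi+o(1)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower} assuming Lemma~\ref{lem:indist}]
Take $\eps_0\le c_1/3$ and $\rho=\eps/c_1$. Repeating an $\eps$-tester $O(1)$ times lowers its error to $c_1/4$. By Lemma~\ref{lem:far}, its acceptance probabilities under $\Dyes$ and $\Dno$ then differ by at least $c_1/2$. The same holds for some fixing of its coins.

Let $q=\lfloor c\max\{(n/\rho)^{2/3},\sqrt n/\rho\}\rfloor$ for a small constant $c$. Then $q\ge n^{3/5}$ and
\[
\xi\le\min\big\{16\sqrt{48}\,\rho q^{3/2}/n,\ 16\rho q/\sqrt n\big\}=O(c).
\]
For small enough $c$, Lemma~\ref{lem:indist} shows that $q$ queries cannot achieve a difference of $c_1/2$. Since $q=\Omega(Q(n,\eps))$, the theorem follows.
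\end{proof}

\subsection{Balanced labelings and transcripts}

Fix the decision tree. For a nonempty set $J$ of points and a point $y$, let
\[
\Delta(J,y)=\{i\in[n]:x_i\ne y_i\text{ for all }x\in J\}.
\]
Consider all pairs $(J,y)$ in which $y$ is the query at a node of the tree and $J$ is a nonempty set of queries at its ancestors. There are at most $4^q$ such pairs. Following the approach of \cite{CWX17a}, call $\phi$ \emph{balanced} if it is typical and, for every such pair with $|\Delta(J,y)|>48q$, at least $8q$ variables $i\in\Delta(J,y)$ have $\phi_i=1-y_i$. Each variable has this label with probability $1/3$, so by a Chernoff bound a given pair fails with probability at most $e^{-2q}$. Thus $\phi$ is balanced with probability $1-o(1)$. We fix a balanced $\phi$ from now on.

As in \cite{BB16,CWX17a}, we record more about an execution than the tree sees. For each query $y$, the \emph{transcript} lists the following, in order.
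\begin{enumerate}
\item For $j=1,2,\dots$, whether $y$ satisfies $T_j$, until two satisfied terms are found or the terms run out. We say that $y$ \emph{hits} the indices of the satisfied terms found.
\item For each index $j$ hit by $y$, the value $h_j(y)$. The first time $h_j$ has shown both values, $j$ becomes \emph{exposed}, and $(k_j,b_j)$ is recorded as well.
\end{enumerate}
The transcript determines the answers to the queries, and it contains at most $2q$ hits. Any initial segment of it is an intersection of conditions on the individual $T_j$ and $h_j$. So under $\Dno$, these objects remain independent given the segment.

Call a transcript \emph{good} if at most $\sqrt\ell$ indices are exposed and their variables $k_j$ are distinct. Let $\nu=8\rho/n$. Note that $\xi=2q\nu\sqrt\ell$ and $\rho/((1-\rho)|D|)\le\nu$.

\begin{claim}\label{clm:good}
Under $\Dno$, the transcript is good with probability at least $1-2\xi-o(1)$.
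\end{claim}

\begin{proof}
When $y$ is queried, let $J_j$ be the set of earlier queries that hit $j$. Call a hit of $j$ by $y$ \emph{long} if $J_j\ne\emptyset$ and $|\Delta(J_j,y)|>48q$.

We first show that long hits are unlikely. Condition on the transcript before $y$, and take $j$ with $J_j\ne\emptyset$ and $|\Delta(J_j,y)|>48q$. Let $V$ be the set of $i\in M$ such that $x_i=\phi_i$ for all $x\in J_j$. Then $T_j$ is a $\theta$-random subset of $V$, conditioned on not being satisfied by certain earlier queries. This condition is an increasing event in $T_j$. By balance, $V$ contains at least $8q$ variables with $y_i\ne\phi_i$. For $y$ to satisfy $T_j$, the term must avoid all of them, which is a decreasing event. By Harris's inequality \cite{Har60}, an increasing event and a decreasing event are nonpositively correlated under a product measure. So $y$ satisfies $T_j$ with conditional probability at most $(1-\theta)^{8q}$. The probability of any long hit is therefore at most $2q^2e^{-8q/\sqrt n}=o(1)$.

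Next, consider a hit by $y$ of an unexposed index $j$ with $J_j\ne\emptyset$, just before $h_j(y)$ is recorded. All that is known about $h_j$ is that it takes a certain value on all of $J_j$. One constant function, of prior probability $(1-\rho)/2$, is consistent with this. For each $k\in D$, at most one of $x_k$ and $x_k\oplus1$ is consistent, and it has prior probability $\rho/(2|D|)$. Hence, for each $k\in D$, the conditional probability that $h_j$ is a literal of $x_k$ is at most $\nu$.

The hit exposes $j$ only if $k_j\in\Delta(J_j,y)$. If the hit is not long, this has probability at most $\nu\ell$. So hits that are not long expose at most $2q\nu\ell$ indices in expectation, and more than $\sqrt\ell$ indices with probability at most $\xi$.

Finally, as long as at most $\sqrt\ell$ indices are exposed, a hit exposes a new index whose variable was recorded earlier with probability at most $\nu\sqrt\ell$. Over $2q$ hits, this adds up to at most $\xi$.
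\end{proof}

\subsection{Comparing the two distributions}

In $\Dyes$, even the unexposed functions $h_j$ are correlated through $s$. The next claim shows that this has little effect on good transcripts.

\begin{claim}\label{clm:ratio}
The probability of each good transcript under $\Dyes$ is at least $1-2\xi$ times its probability under $\Dno$.
\end{claim}

\begin{proof}
Fix a good transcript of positive probability under $\Dno$. Its conditions on the terms are equally likely under the two distributions, so we compare its conditions on the functions $h_j$. In $\Dyes$ these functions are independent given $s$.

If $j$ is exposed, the transcript specifies $h_j$. This has probability $\rho/(2|D|)$ under $\Dno$. Under $\Dyes$, given $s$, it has twice that probability if $s_{k_j}=b_j$, and probability $0$ otherwise. Let $\mathcal E$ be the event that $s_{k_j}=b_j$ for all exposed $j$. Since the variables $k_j$ are distinct, $\Pr[\mathcal E]$ cancels these factors of $2$ exactly.

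Suppose $j$ is hit but not exposed. Let $v_j$ be its recorded value, let $y^j$ be a query that hits it, and let $A_j\subseteq D$ be the set of variables on which all queries hitting $j$ agree. The transcript says that $h_j$ is the constant $v_j$, or equals $x_k\oplus y^j_k\oplus v_j$ for some $k\in A_j$. Under $\Dno$ this has probability $\pi_j=(1-\rho)/2+\rho|A_j|/(2|D|)$. Under $\Dyes$, given $s$, it has probability $\pi_j(1+u_j)$, where
\[
u_j=\frac{\rho}{2|D|\pi_j}\sum_{k\in A_j}(-1)^{s_k\oplus y_k^j\oplus v_j}.
\]
The ratio of the two probabilities of the transcript is therefore $\E\big[\prod_j(1+u_j)\mid\mathcal E\big]$, where the product has at most $2q$ factors.

The coefficient in front of the sum is at most $\nu$, and $|u_j|\le\rho/(1-\rho)\le1/2$. The event $\mathcal E$ fixes at most $\sqrt\ell$ bits of $s$ and leaves the others uniform. Hence
\[
\big|\E[u_j\mid\mathcal E]\big|\le\nu\sqrt\ell\qquad\text{and}\qquad\E[u_j^2\mid\mathcal E]\le\nu^2(\ell+n)\le2\nu^2n.
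\]
We have $\ln(1+u)\ge u-u^2$ for $|u|\le1/2$. By Jensen's inequality, the ratio is at least
\[
\exp\big(-2q\nu\sqrt\ell-4q\nu^2n\big)=\exp\big(-\xi-16\rho\xi/\sqrt\ell\big)\ge1-2\xi.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:indist}]
For each balanced $\phi$, Claims~\ref{clm:good} and~\ref{clm:ratio} show that the two distributions of the transcript have total variation distance at most $4\xi+o(1)$. The labeling has the same distribution in $\Dyes$ and $\Dno$ and is balanced with probability $1-o(1)$. Since the transcript determines the output of the tree, the lemma follows.
\end{proof}

\begin{remark}\label{rem:tiny}
Every $\eps$-tester needs $\Omega(1/\eps)$ queries when $2^{-n}\le\eps\le1/8$. To see this, split the cube into the $2^{n-2}$ squares spanned by the first two variables. Let $f=x_1\oplus x_2$ on $\lceil\eps2^n\rceil$ randomly chosen squares, and $f=0$ elsewhere. Then $f$ is $\eps$-far from unate, but any fixed query distinguishes it from the zero function with probability at most $8\eps$. For $\eps<2^{-\sqrt n/20}$ we have $Q(n,\eps)=O(\sqrt n/\eps)=O(\log(1/\eps)/\eps)$. So in this range Theorem~\ref{thm:main} is optimal up to a factor of $O(\log n\cdot\log(1/\eps))$.
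\end{remark}

\begin{thebibliography}{CCCPS25}

\bibitem[BB16]{BB16} A.~Belovs and E.~Blais. A polynomial lower bound for testing monotonicity. In \emph{STOC}, 2016.

\bibitem[BCPRS20]{BCPRS20} R.~Baleshzar, D.~Chakrabarty, R.~K.~S. Pallavoor, S.~Raskhodnikova, and C.~Seshadhri. Optimal unateness testers for real-valued functions: Adaptivity helps. \emph{Theory of Computing}, 16(3):1--36, 2020.

\bibitem[BDK26]{BDK26} Y.~Bao, A.~De, and S.~Kannan. Testing and estimating the maximum influence of Boolean functions. arXiv:2612.48966.

\bibitem[BKR20]{BKR20} H.~Black, I.~Kalemaj, and S.~Raskhodnikova. Isoperimetric inequalities for real-valued functions with applications to monotonicity testing. arXiv:2011.09441.

\bibitem[BMPR16]{BMPR16} R.~Baleshzar, M.~Murzabulatov, R.~K.~S. Pallavoor, and S.~Raskhodnikova. Testing unateness of real-valued functions. arXiv:1608.07652.

\bibitem[CCCPS25]{CCCPS25} M.~Chen, X.~Chen, H.~Cui, W.~Pires, and J.~Stockwell. Boolean function monotonicity testing requires (almost) $n^{1/2}$ queries. arXiv:2511.04558.

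\bibitem[CS19]{CS19} D.~Chakrabarty and C.~Seshadhri. Adaptive Boolean monotonicity testing in total influence time. In \emph{ITCS}, 2019.

\bibitem[CW19]{CW19} X.~Chen and E.~Waingarten. Testing unateness nearly optimally. In \emph{STOC}, 2019. arXiv:1904.05309.

\bibitem[CWX17a]{CWX17a} X.~Chen, E.~Waingarten, and J.~Xie. Beyond Talagrand functions: New lower bounds for testing monotonicity and unateness. In \emph{STOC}, 2017.

\bibitem[CWX17b]{CWX17b} X.~Chen, E.~Waingarten, and J.~Xie. Boolean unateness testing with $\tilde O(n^{3/4})$ adaptive queries. In \emph{FOCS}, 2017.

\bibitem[GGLRS00]{GGLRS00} O.~Goldreich, S.~Goldwasser, E.~Lehman, D.~Ron, and A.~Samorodnitsky. Testing monotonicity. \emph{Combinatorica}, 20(3):301--337, 2000.

\bibitem[Har60]{Har60} T.~E. Harris. A lower bound for the critical probability in a certain percolation process. \emph{Proceedings of the Cambridge Philosophical Society}, 56:13--20, 1960.

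\bibitem[KMS18]{KMS18} S.~Khot, D.~Minzer, and M.~Safra. On monotonicity testing and Boolean isoperimetric-type theorems. \emph{SIAM Journal on Computing}, 47(6):2238--2276, 2018.

\bibitem[KS16]{KS16} S.~Khot and I.~Shinkar. An $\tilde O(n)$ queries adaptive tester for unateness. In \emph{RANDOM}, 2016.

\bibitem[PRW20]{PRW20} R.~K.~S. Pallavoor, S.~Raskhodnikova, and E.~Waingarten. Approximating the distance to monotonicity of Boolean functions. In \emph{SODA}, 2020.

\bibitem[Tal96]{Tal96} M.~Talagrand. How much are increasing sets positively correlated? \emph{Combinatorica}, 16(2):243--258, 1996.

\end{thebibliography}

\end{document}
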